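\documentclass[10pt, reqno]{amsart}
\usepackage{amsthm, amsmath, amssymb, geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{thmc}{Theorem C}
\newtheorem*{thmd}{Theorem D}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H^2}
\newcommand{\PP}{\mathbb P}
\newcommand{\g}{\mathfrak g}
\newcommand{\A}{\mathcal A}
\newcommand{\U}{\mathcal U}
\newcommand{\T}{\mathcal T}
\newcommand{\dbar}{\bar\partial}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PSL}{\mathrm{PSL}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ad}{Ad}

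\begin{document}
\title{A global Bers theorem for quasi-Hitchin representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A quasi-Hitchin representation of a closed surface group into $\PSL(n,\C)$, $n\geq3$, uniformizes a compact complex manifold of dimension $2n-3$. We prove a version of Bers' simultaneous uniformization theorem for these manifolds on the whole quasi-Hitchin space. The marked complex structure determines the representation up to conjugation and duality. If the complex structures converge, then the representations subconverge to a quasi-Hitchin representation. For $n\geq4$, in any holomorphic family the uniformized fibers form a Zariski open set. For $n=3$ the same holds on a Zariski open set of representations that contains the Hitchin and quasi-Fuchsian loci.

For even $n$ we construct limits that are not uniformized, so the literal generalization of Bers' theorem asked about by Dumas and Sanders is false. The positive results extend to other complex simple groups. They rest on a Hartogs theorem across Anosov limit sets that needs no bound on Hausdorff dimension, and on a length-area inequality.
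\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Fix a closed oriented surface $S$ of genus $\mathrm g\geq2$ and write $\Gamma=\pi_1(S)$. A quasi-Fuchsian representation $\Gamma\to\PSL(2,\C)$ acts cocompactly on the complement of a Jordan curve in $\C\PP^1$, and the quotient is a complex structure on $S\sqcup\overline S$. By Bers' theorem \cite{Bers}, this identifies quasi-Fuchsian space with the Teichm\"uller space $\T(S\sqcup\overline S)=\T(S)\times\T(\overline S)$. The theorem can be read in two ways. It exhibits a space of complex representations as the product of its real locus with the conjugate. It also says that a representation is equivalent to the complex structure of a compact quotient.

In higher rank the two readings separate. El Emam and Sagman \cite{ES1} develop the first one for $\SL(3,\C)$. Using complex affine spheres, they continue the Labourie-Loftin parametrization to a large open subset of $\mathrm{Hit}_3(S)\times\overline{\mathrm{Hit}_3(S)}$. They give evidence that the continuation is not global, and they leave open its relation to Anosov representations and to geometric structures. Dumas and Sanders \cite{DS2} develop the second reading. They prove that an Anosov representation whose limit set has small Hausdorff dimension accounts for all small deformations of its quotient manifold, and they ask whether a global statement holds for surface groups \cite[\S1.1]{DS2}. Their smallness hypothesis is never satisfied by a surface group in $\SL(3,\C)$.

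In this paper we prove a global theorem of the second kind. It applies arbitrarily far from the Hitchin locus, and it includes $\SL(3,\C)$.

\subsection{Bers theorem for $\SL(n,\C)$}
Hitchin representations are Borel Anosov \cite{Lab}. Let $\A_n\subset\Hom(\Gamma,\PSL(n,\C))$ be the connected component of the set of Borel Anosov representations that contains them. Its elements are the \textbf{quasi-Hitchin} representations. It contains the quasi-Fuchsian representations, composed with the irreducible representation of $\PSL(2,\C)$.

Each $\rho\in\A_n$ has a limit curve $(\xi^1,\dots,\xi^{n-1})$ in the variety of complete flags. Let $X_n$ be the variety of pairs $(L,H)$, where $L$ is a line in a hyperplane $H\subset\C^n$, and set
\[
\Omega_\rho=X_n\setminus\{(L,H): L\subset\xi^i(x)\subset H\text{ for some }i\text{ and some }x\in\partial\Gamma\}.
\]
By \cite{GW,KLP}, the quotient $W_\rho=\Gamma\backslash\Omega_\rho$ is a compact complex manifold. For $n=2$ it is Bers' pair of Riemann surfaces. For $n\geq3$ it is connected, with fundamental group $\Gamma$, and the underlying smooth manifold $W$ does not depend on $\rho$. We obtain a continuous map
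\[
\U\colon\A_n\to\T(W),\qquad \rho\mapsto[W_\rho],
\]
to the Teichm\"uller space of all marked complex structures on $W$ (see Section \ref{sec:teich}). A subset of a complex space is called Zariski open if its complement is a closed analytic set.

\begin{thma}
Let $n\geq3$.
\begin{enumerate}
\item $\U(\rho)=\U(\rho')$ if and only if $\rho'$ is conjugate to $\rho$ or to its dual.
\item The map $\U$ is open on a Zariski open subset $\A_n^*\subset\A_n$ that contains all Hitchin and quasi-Fuchsian representations. For $n\geq4$, $\A_n^*=\A_n$.
\item If $\rho_j\in\A_n$ and $\U(\rho_j)$ converges in $\T(W)$, then a subsequence of $(\rho_j)$ converges, after conjugation, to a point of $\A_n$.
\end{enumerate}
\end{thma}

In (3), nothing is assumed about the limiting complex structure. So, as for Kleinian groups, representations can neither diverge nor lose the Anosov property while the complex structure of the quotient stays bounded.

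\subsection{Deformations in the large}
The existence half of Bers' theorem says that every deformation of the quotient, however large, is again a quotient. In higher rank it takes the following form. Let $\mathcal{QH}_n$ be the image of $\A_n$ in the character variety modulo duality.

\begin{thmb}
Let $n\geq3$, and let $\mathcal M\to B$ be a holomorphic family of compact complex manifolds over a reduced complex space. The set $B^*$ of points $b$ such that $M_b\cong W_{\rho_b}$ for some $\rho_b\in\A_n^*$ is Zariski open in $B$.

If $B$ is a simply connected manifold and $B^*\neq\emptyset$, then the map $b\mapsto[\rho_b]$, defined by marking the family, extends to a holomorphic map $B\to\mathcal{QH}_n$.
\end{thmb}

Thus, over an irreducible base, one uniformized fiber forces all fibers outside a proper analytic subset to be uniformized. Applied to Kuranishi families, Theorem B shows that the closure of $\U(\A_n^*)$ is everywhere a union of local irreducible components of $\T(W)$.

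Dumas and Sanders ask whether the quasi-Hitchin space is isomorphic to the Teichm\"uller stack of $W$. Theorems A and B say that this is true to a large extent. It is not true literally, because the exceptional set in Theorem B can be non-empty.

\begin{thmc}
Let $n\geq4$ be even and let $\rho\in\A_n$ be quasi-Fuchsian. There is a holomorphic family $\mathcal M\to\C$ such that $M_t\cong W_\rho$ for $t\neq0$, while $M_0$ is not biholomorphic to $W_{\rho'}$ for any $\rho'\in\A_n$. In particular, the image of $\U$ is not closed.
\end{thmc}

We prove Theorems A and B for all complex simple groups and all Kapovich-Leeb-Porti domains that satisfy a codimension condition on Schubert varieties (Theorem \ref{thm:general}). The condition does not involve the representation.

\begin{remark}
We do not classify the exceptional fibers, and we do not know whether any exist for odd $n$. We also do not know whether $\A_3^*=\A_3$, or whether $\T(W)$ has further irreducible components.
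\end{remark}

\subsection{Analytic results}
Two results replace the theory of quasiconformal maps. In the general setting, $\Omega_\rho$ is the complement in a flag variety $X$ of a circle's worth of subvarieties of codimension $c$. For $X_n$ one has $c=n-1$. The circle is usually fractal, and the extension theorems used in \cite{DS1,DS2} need control of its Hausdorff dimension. We show that only its topology matters.

\begin{thmd}
Suppose that $c\geq2$. For every holomorphic vector bundle $E$ on $X$ and every $q\leq c-2$, the restriction map $H^q(X,E)\to H^q(\Omega_\rho,E)$ is an isomorphism.
\end{thmd}

The second result is Proposition \ref{prop:lengtharea}. It bounds all the eigenvalue gaps of $\rho$ from below in terms of the geometry of one fundamental domain in $\Omega_\rho$.

\subsection{Outline of the paper}
Section \ref{sec:prelim} fixes the setting, and Section \ref{sec:ext} proves Theorem D. In Section \ref{sec:local} we treat isomorphisms and small deformations of $W_\rho$, with a separate estimate for $\SL(3,\C)$. In Section \ref{sec:closed} we prove the length-area inequality and deduce that a limit of uniformized $(G,X)$-structures is uniformized.

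Convergence of complex structures does not imply convergence of $(G,X)$-structures, and Section \ref{sec:global} bridges this gap. We compactify the space of $(G,X)$-structures on the fibers of a family by adding an analytic set, and we control the holonomy near that set by function theory. Theorems A, B and C are proved there.

\subsection{Related work}
The closest result is the local theorem of \cite{DS2}. For surface groups it gives an open embedding on a neighbourhood of the quasi-Fuchsian locus, and in most types of the Hitchin locus, when the group is not of type $A_1,A_2,A_3$ or $B_2$. The passage from the cohomology of $\Omega_\rho$ to small deformations of $W_\rho$ in Section \ref{sec:local} follows the strategy of that paper.

The theorem of \cite{ES1} is extended to all groups of rank $2$ in \cite{ES2}; see also \cite{RT}. Farre, Pozzetti and Viaggi \cite{FPV} extend the Ahlfors-Bers map to hyperconvex representations. Their target is a product of infinite-dimensional Teichm\"uller spaces of a lamination. A closedness theorem in the spirit of Proposition \ref{prop:clopen}, for manifolds modelled on a rank one Lie group, is due to Tholozan \cite{Tho}.

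Several classical ideas enter the proofs: Serre's duality on open manifolds \cite{Serre}, Gr\"otzsch's length-area method, Labourie's cross ratios, and Gromov's description of geometric structures by orbits of jets \cite{Gro}. Following vector fields into a limiting fiber is a method of Siu \cite{Siu}. The degeneration of $X_n$ behind Theorem C comes from a known degeneration of the tangent bundle of $\PP^{n-1}$, attributed to Hwang in \cite[\S6]{PS}; compare \cite[Example 3.2]{WW}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Flag varieties and thickenings}
Let $G$ be a complex simple Lie group of adjoint type, with Lie algebra $\g$. Fix a maximal torus $\mathsf T$, a Borel subgroup containing it, and a compatible maximal compact subgroup $K$. Let $w_0\in K$ represent the longest element of the Weyl group.

Let $X=G/Q$ be a flag variety of dimension $N$, with a $K$-invariant K\"ahler metric. We write $T$ for holomorphic tangent bundles. By \cite{Bott}, $H^1(X,T)=0$. We assume that $H^0(X,T)=\g$, which holds for $X_n$ and for all complete flag varieties \cite{Dem}. Sending a point to its isotropy subalgebra identifies $X$ with a conjugacy class of subalgebras of $\g$. The group $\Aut(X)$ consists of the automorphisms of $\g$ preserving this class, and it contains $G$ with finite index.

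\begin{defn}
A \textbf{balanced thickening} is a closed union of Schubert cells $\Phi\subset X$ such that every $\mathsf T$-fixed point lies in exactly one of $\Phi$ and $\Phi^-=w_0\Phi$.
\end{defn}

The set $\Phi\cap\Phi^-$ is projective and $\mathsf T$-invariant with no fixed point, so it is empty. The stabilizer $P$ of $\Phi$ is a parabolic subgroup that is conjugate to its opposite. It corresponds to the set $\Theta$ of simple roots $\alpha$ whose reflection $s_\alpha$ does not preserve the set of $\mathsf T$-fixed points of $\Phi$. We put
\[
d=\dim\Phi,\qquad c=N-d,
\]
and \emph{we assume throughout that $c\geq2$}.

\begin{example}\label{ex:Xn}
Identify $X_n$ with the variety of rank one nilpotent matrices in $\PP(\mathfrak{sl}_n)$, by taking image and kernel. The strictly upper triangular ones form a balanced thickening $\Phi$, and the strictly lower triangular ones form $\Phi^-$. Here $P$ is the Borel subgroup. The components of $\Phi$ are the products $\PP^{i-1}\times\PP^{n-i-1}$, so $N=2n-3$, $d=n-2$ and $c=n-1$.
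\end{example}

\begin{example}
In a complete flag variety, take all cells of dimension less than $N/2$, and one cell from each pair $\{w,w_0w\}$ of dimension $N/2$. This balanced thickening has $c=\lceil N/2\rceil$. Hence $c\geq3$ unless $G$ has type $A_1$, $A_2$ or $B_2$.
\end{example}

\subsection{Anosov representations}
Choose a hyperbolic metric on $S$, so that $\Gamma$ acts on $\HH$. Let $\ell(\gamma)$ be the translation length of $\gamma\neq1$ and $\gamma^\pm\in\partial\HH$ its fixed points. Let $\mu$ be the Cartan projection of $G$ and $\lambda(g)=\lim_j\mu(g^j)/j$ the Jordan projection. By Kassel and Potrie \cite{KP}, a representation $\rho\colon\Gamma\to G$ is \textbf{$P$-Anosov} if and only if, for some $\varepsilon>0$,
\begin{equation}\label{eq:gap}
\alpha(\lambda(\rho(\gamma)))\geq\varepsilon\,\ell(\gamma)\qquad\text{for all }\gamma\in\Gamma,\ \alpha\in\Theta.
\end{equation}
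We use the following known facts.
\begin{enumerate}
\item[(A1)] $P$-Anosov representations form an open set. Each has an equivariant limit map $\xi_\rho\colon\partial\HH\to G/P$, and $\xi_\rho(x)$ is continuous in $(\rho,x)$. Distinct points are sent to opposite parabolics, and $\xi_\rho(\gamma^+)$ is the attracting fixed point of $\rho(\gamma)$ \cite{GW}.
\end{enumerate}
If $\xi_\rho(x)=gP$, put $\Lambda_x=g\Phi$. These subvarieties are pairwise disjoint. Set $\Lambda=\bigcup_x\Lambda_x$ and $\Omega_\rho=X\setminus\Lambda$.
\begin{enumerate}
\item[(A2)] Suppose that $\gamma_j\to x$ and $\gamma_j^{-1}\to y$, with $x,y\in\partial\HH$, and let $\rho(\gamma_j)=k_ja_jk_j'$ be Cartan decompositions. Then $k_j\Phi\to\Lambda_x$ and $(k_j')^{-1}\Phi^-\to\Lambda_y$ \cite{GGKW}. For compact $F\subset X\setminus\Lambda_y$, the sets $\rho(\gamma_j)F$ accumulate only on $\Lambda_x$ \cite{KLP}.
\item[(A3)] The action of $\Gamma$ on $\Omega_\rho$ is free, proper and cocompact \cite{KLP}. The quotients $W_\rho$ form a holomorphic family over the complex space of $P$-Anosov representations \cite[\S3]{DS2}.
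\item[(A4)] If $\rho_j\in\Hom(\Gamma,G)$ and $\lambda(\rho_j(\gamma))$ is bounded for each $\gamma$, then a subsequence of $(\rho_j)$ converges after conjugation \cite{Par}.
\end{enumerate}

Let $\A$ be the component of the set of $P$-Anosov representations containing the Fuchsian ones, composed with the principal embedding of $\PSL(2,\C)$. It is invariant under $G$ and under $\Aut(\Gamma)$.

\begin{lem}\label{lem:sc}
For $\rho\in\A$, the domain $\Omega_\rho$ is connected and simply connected.
\end{lem}
\begin{proof}
If $\rho$ is Fuchsian, then $\Lambda$ is swept out by one $\Lambda_x$ under a circle subgroup. So it is a compact semialgebraic set of real codimension at least $2c-1\geq3$ in the simply connected manifold $X$. The general case follows from (A3) and Ehresmann's theorem.
\end{proof}

Since $\HH$ is contractible, there are smooth equivariant maps $\Pi\colon\Omega_\rho\to\HH$. They are proper, by cocompactness.

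\begin{lem}\label{lem:Pi}
Setting $\Pi(\Lambda_x)=x$ extends any such map to a continuous map $\Pi\colon X\to\HH\cup\partial\HH$.
\end{lem}
\begin{proof}
The restriction to $\Lambda$ has closed graph, so it is continuous. Suppose that $p_j\in\Omega_\rho$ tends to $p\in\Lambda$. Write $p_j\in\rho(\gamma_j)F$ with $F\subset\Omega_\rho$ compact. Along any subsequence such that $\gamma_j\to x$ and $\gamma_j^{-1}$ converges, we have $\Pi(p_j)\to x$, and $p\in\Lambda_x$ by (A2).
\end{proof}

\subsection{Teichm\"uller space}\label{sec:teich}
Let $W$ be the smooth manifold underlying one $W_\rho$ with $\rho\in\A$, so that $\pi_1(W)=\Gamma$.

\begin{defn}
The \textbf{Teichm\"uller space} $\T(W)$ is the space of complex structures on $W$, with the $C^\infty$ topology, modulo the diffeomorphisms that induce inner automorphisms of $\Gamma$.
\end{defn}

By (A3), $\U(\rho)=[W_\rho]$ defines a continuous map $\A\to\T(W)$. In \cite{DS2} one divides only by isotopies, and then $\U$ is a priori defined only on the universal cover of $\A$. The family in Theorem C gives a non-closed image for either convention.

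A \textbf{family} is a proper smooth holomorphic map $\mathcal M\to B$ with connected fibers. A \textbf{marking} is a locally constant identification of the fundamental groups of the fibers with $\Gamma$, up to conjugation. By Kuranishi's theorem \cite{Kur}, a compact complex manifold $(W,J)$ has a semi-universal family over a germ $(\mathrm{Kur},0)$. Moreover, if $J_j\to J$, then for large $j$ there are marked isomorphisms from $(W,J_j)$ to fibers over points $b_j\to0$. Since the quotient map to $\T(W)$ is open, a sequence converging to $[J]$ has representatives converging to $J$.

\section{Extension across the limit set}\label{sec:ext}
Fix a $P$-Anosov representation $\rho$, a map $\Pi$ as in Lemma \ref{lem:Pi}, and a holomorphic vector bundle $E$ on $X$. Write $\Omega=\Omega_\rho$, and let $E'=E^*\otimes\mathcal K_X$, where $\mathcal K_X$ is the canonical bundle. For a compact set $A\subset X$, let $H^i(A,E')$ be the cohomology of the sheaf of germs of holomorphic sections along $A$. It is the direct limit of the cohomology of the neighbourhoods of $A$. There is an exact sequence
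\begin{equation}\label{eq:les}
H^{i-1}(\Lambda,E')\to H^i_c(\Omega,E')\to H^i(X,E')\to H^i(\Lambda,E').
\end{equation}

A \textbf{half-disc} at $x\in\partial\HH$ is a set $D=\{|\zeta|<r,\ \operatorname{Im}\zeta\geq0\}$ in an upper half-plane model with $x=0$. The sets $\Pi^{-1}(D)$ form a basis of neighbourhoods of $\Lambda_x$.

\subsection{Cohomology of the limit set}

\begin{lem}\label{lem:MV}
We have $H^i(\Lambda,E')=0$ for $i\geq d+2$. The image of $H^{d+1}(\Lambda,E')$ in $H_c^{d+2}(\Omega,E')$ lies in the span of the cup products $\Pi^*[\omega]\cup[\eta]$, where $D$ is a half-disc, $[\omega]\in H^2_c(D\cap\HH,\C)$, and $[\eta]\in H^d(\Pi^{-1}(D),E')$.
\end{lem}
\begin{proof}
A compact analytic set of dimension $d$ has a basis of $(d+1)$-complete neighbourhoods \cite{Dly}. By the Andreotti-Grauert vanishing theorem \cite{AG}, it follows that $H^i(\Lambda_x,E')=0$ for $i>d$.

Hence a given class in $H^i(\Lambda,E')$, $i>d$, vanishes on the preimage of every sufficiently short closed arc. Cut $\partial\HH$ into an even number of such arcs, at points $x_1,\dots,x_{2r}$. Let $\Lambda'$ and $\Lambda''$ be the preimages of the unions of the even and of the odd arcs. By the Mayer-Vietoris sequence for $\Lambda=\Lambda'\cup\Lambda''$, our class is a sum of coboundaries of classes in the groups $H^{i-1}(\Lambda_{x_l},E')$. These groups vanish for $i\geq d+2$.

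Let $i=d+1$. A class on $\Lambda_{x_l}$ extends to a class $[\eta]$ on $V=\Pi^{-1}(D)$, where $D$ is a half-disc at $x_l$ containing no other cut point. We must apply the connecting maps of the two sequences
\[
0\to\C_\Lambda\to\C_{\Lambda'}\oplus\C_{\Lambda''}\to\C_{\Lambda'\cap\Lambda''}\to0,\qquad
0\to\C_\Omega\to\C_X\to\C_\Lambda\to0,
\]
tensored over $\C$ with $\mathcal O(E')$. We can do so in cohomology with compact supports in $V$. Both sequences are pulled back by the proper map $\Pi$, and connecting maps commute with $\Pi^*$ and with the cup product by $[\eta]$. So $1\cup[\eta]$ is sent to a class of the form $\Pi^*[\omega]\cup[\eta]$.
\end{proof}

\subsection{Vanishing of residues}
The next lemma is needed in the top degree $q=c-2$. The integral in it is a residue along $\Lambda_x$. The point is that it can equally be computed along any nearby $\Lambda_y$.

\begin{lem}\label{lem:residue}
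Let $\theta$ be a smooth $\dbar$-closed $E$-valued $(0,c-2)$-form on $\Omega$. Let $D$ be a half-disc at $x$, let $\omega$ be a $2$-form with compact support in $D\cap\HH$, and let $\eta$ be a smooth $\dbar$-closed $E^*$-valued $(N,d)$-form on $V=\Pi^{-1}(D)$. Then
\[
\int_V\Pi^*\omega\wedge\theta\wedge\eta=0.
\]
\end{lem}
\begin{proof}
\emph{Step 1: reduction to a local statement.} The form $\theta\wedge\eta$ has type $(N,N-2)$, so it is closed. By Stokes' theorem, the integral depends on $\omega$ only through $\int\omega$. We may therefore take $\omega=d\psi\wedge d\chi$. Here $\psi$ is a radial cutoff function equal to $1$ near $x=0$, and $\chi$ is a function of $\arg\zeta$, equal to $0$ near $\arg\zeta=0$ and to $1$ near $\arg\zeta=\pi$.

The form $\beta=\dbar(\chi\circ\Pi)\wedge\theta$ vanishes near $\Lambda\setminus\Lambda_x$. So it extends by zero to a smooth $\dbar$-closed $(0,c-1)$-form on $V\setminus\Lambda_x$. By Stokes' theorem again,
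\begin{equation}\label{eq:res}
\int_V\Pi^*\omega\wedge\theta\wedge\eta=\int_Vd\psi_1\wedge\beta\wedge\eta
\end{equation}
for any $\psi_1\in C_c^\infty(V)$ equal to $1$ near $\Lambda_x$. The right side is zero if the class of $\beta$ extends to $V$. The obstruction to this lies in the local cohomology group $H^c_{\Lambda_x}(V,E)$.

By Scheja's theorem \cite{Sch}, the local cohomology sheaves of $E$ along an analytic set vanish in degrees less than its codimension. Applied to $\Lambda_x$, this shows that the obstruction is a section of a sheaf. Applied to the singular set and the lower-dimensional components, it shows that this section is determined by its germs at the smooth points where $\Lambda_x$ has dimension $d$.

Near such a point, trivialize $E$ and take coordinates $(z,w)$ on a neighbourhood of a closed polydisc $\overline\Delta^d\times\overline\Delta^c$, with $\Lambda_x=\{w=0\}$. We treat each component of $\theta$ separately. The \v Cech cover by the sets $\{w_l\neq0\}$ identifies $H^{c-1}(\Delta^d\times(\Delta^c\setminus0),\mathcal O)$ with a space of Laurent series in $w$ in which all exponents are negative. Up to a constant, the coefficients of the class of $\beta$ are the values on monomials of the functionals
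\[
R(h)=\int_\Sigma d\psi_2\wedge\beta\wedge h(w)\,dw_1\wedge\dots\wedge dw_c,\qquad\Sigma=\{z\}\times\Delta^c,
\]
where $\psi_2\in C_c^\infty(\Sigma)$ equals $1$ near $w=0$. It remains to show that $R(h)=0$ for every slice $\Sigma$ and every polynomial $h$.

\emph{Step 2: moving the residue.} The slice $\overline\Sigma$ meets $\Lambda_x$ only at $w=0$. So there is a half-disc $D'$ at $x$ whose closure misses $\Pi(\partial\Sigma)$, and $\Pi|_\Sigma$ is proper over $D'$. The argument for \eqref{eq:res}, carried out on $\Sigma$, gives
\[
R(h)=\pm\int_\Sigma\Pi^*\omega'\wedge\theta\wedge h(w)\,dw_1\wedge\dots\wedge dw_c
\]
for every $2$-form $\omega'$ of integral $1$ with compact support in $D'\cap\HH$.

Choose $y\neq x$ in $D'\cap\partial\HH$. The set $\Lambda_y\cap\Sigma$ is a compact analytic subset of a polydisc, so it is finite. It does not contain $0$, so some linear form has no zero on it. Applying Runge's theorem in that one variable, we find polynomials $h_j$ that tend uniformly to $1$ near $0$ and to $0$ near $\Lambda_y\cap\Sigma$. Taking $\omega'$ supported close to $x$ gives $R(hh_j)\to R(h)$. Taking $\omega'$ supported close to $y$ gives $R(hh_j)\to0$. Hence $R(h)=0$.
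\end{proof}

\subsection{Proof of Theorem D}
Let $q\leq c-2$ and $i=N-q\geq d+2$. By \eqref{eq:les} and Lemma \ref{lem:MV}, the map $H^i_c(\Omega,E')\to H^i(X,E')$ is onto. By Serre duality on $X$, the restriction $H^q(X,E)\to H^q(\Omega,E)$ is therefore injective.

Let $\theta$ be a $\dbar$-closed $E$-valued $(0,q)$-form on $\Omega$. Integration against $\theta$ is a functional on $H^i_c(\Omega,E')$. It vanishes on the image of $H^{i-1}(\Lambda,E')$, by Lemma \ref{lem:MV} if $q<c-2$, and by Lemmas \ref{lem:MV} and \ref{lem:residue} if $q=c-2$. So it factors through $H^i(X,E')$. After subtracting a closed form defined on $X$, we may assume that $\theta$ annihilates all $\dbar$-closed currents with compact support in $\Omega$. If $q=0$, this means that $\theta=0$.

If $q\geq1$, then by the Hahn-Banach theorem $\theta$ lies in the closure of the range of $\dbar$. We show that this range is closed, following \cite{Serre}. By the closed range theorem for Fr\'echet spaces, it suffices that the transpose, which is $\dbar$ on compactly supported currents, have weak-$*$ closed range in degree $i+1$. By Lemma \ref{lem:MV}, $H_c^{i+1}(\Omega,E')\cong H^{i+1}(X,E')$. So the range of the transpose consists of the closed currents that annihilate all closed $E$-valued $(0,q-1)$-forms on $X$. These conditions are weak-$*$ closed. Hence $\theta$ is exact. \qed

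\section{Isomorphisms and small deformations}\label{sec:local}
By Theorem D, for every $\rho\in\A$ we have
\begin{equation}\label{eq:H0}
H^0(\Omega_\rho,T)=\g,\qquad\text{and}\qquad H^1(\Omega_\rho,T)=0\ \text{ if }c\geq3.
\end{equation}

\subsection{Recovering the representation}

\begin{prop}\label{prop:torelli}
If $\U(\rho)=\U(\rho')$, then $\rho$ and $\rho'$ are conjugate in $\Aut(X)$.
\end{prop}
\begin{proof}
A marked isomorphism lifts to an equivariant biholomorphism $f\colon\Omega_\rho\to\Omega_{\rho'}$. By \eqref{eq:H0}, $f_*$ is an automorphism of $\g$. It takes the isotropy subalgebra of $p$ to that of $f(p)$. So $f_*\in\Aut(X)$, and $f$ is its restriction to $\Omega_\rho$.
\end{proof}

\begin{prop}\label{prop:complete}
Suppose that $H^1(\Omega_\rho,T)^\Gamma=0$. Then a classifying map $\kappa\colon(\A,\rho)\to(\mathrm{Kur},0)$ to the Kuranishi space of $W_\rho$ has a holomorphic section. Consequently $\U$ is open at $\rho$, and every deformation of $W_\rho$ is locally of the form $b\mapsto W_{\rho_b}$, with $\rho_b$ holomorphic in $b$.
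\end{prop}
\begin{proof}
Let $(R,\mathfrak m)$ be the local ring of $\mathrm{Kur}$, and put $R_j=R/\mathfrak m^{j+1}$ and $I_j=\mathfrak m^{j+1}/\mathfrak m^{j+2}$. Let $\widetilde W_j$ be the universal cover of the Kuranishi family over $R_j$. We construct compatible trivializations $\widetilde W_j\cong\Omega_\rho\times\operatorname{Spec}R_j$ in which $\Gamma$ acts by homomorphisms $\rho_j\colon\Gamma\to G(R_j)$.

Suppose that this is done for $j$. The difference between $\widetilde W_{j+1}$ and the trivial extension of $\widetilde W_j$ is a class in $H^1(\Omega_\rho,T)\otimes I_j$. Each automorphism $\rho_j(\gamma)$ extends to $\widetilde W_{j+1}$. It also extends to the trivial extension, since $G$ is smooth. So the class is $\Gamma$-invariant, hence zero, and the trivialization extends. The action of $\gamma$ now differs from a lift of $\rho_j(\gamma)$ to $G(R_{j+1})$ by an element of $H^0(\Omega_\rho,T)\otimes I_j=\g\otimes I_j$. Thus it belongs to $G(R_{j+1})$.

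We obtain a formal map $\tau\colon\mathrm{Kur}\to\A$ that pulls back the family of (A3) to the Kuranishi family. By semi-universality, $\kappa\circ\tau$ is the identity on the Zariski tangent space, so it is a formal automorphism. Therefore $\kappa$ has a formal section. By Artin's approximation theorem \cite{Art}, it has a holomorphic one. The remaining claims follow from Kuranishi's theorem.
\end{proof}

When $c\geq3$ the proposition applies at every point, and we set $\A^*=\A$.

\subsection{The case of $\SL(3,\C)$}
For $X=X_3$ we have $c=2$, so Theorem D does not reach $H^1$. We use a Poincar\'e series to treat the invariant classes.

\begin{lem}\label{lem:poincare}
Let $\rho\in\A_3$, and suppose that $\sum_\gamma e^{-2\alpha(\mu(\rho(\gamma)))}<\infty$ for both simple roots $\alpha$. Then the pull-back map $H^1(W_\rho,T)\to H^1(\Omega_\rho,T)$ is zero.
\end{lem}
\begin{proof}
Choose $\chi\in C_c^\infty(\Omega_\rho)$ whose translates $\chi_\gamma=\chi\circ\rho(\gamma)^{-1}$ sum to $1$, and let $F$ be its support. View $X$ in $\PP(\mathfrak{sl}_3)$ as in Example \ref{ex:Xn}. Since $\mathcal K_X=\mathcal O(-2)$, the complex Jacobian of $g\in G$ has norm
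\[
|J_g([v])|=\|v\|^2/\|\Ad(g)v\|^2.
\]
Write $\rho(\gamma)=kak'$. By (A2), for all but finitely many $\gamma$, the set $k'F$ stays a definite distance from $\Phi^-$. A point of $X$ whose strictly upper triangular part vanishes belongs to $\Phi^-$. So for $[v]\in F$, the strictly upper triangular part of $\Ad(k')v$ has norm at least a fixed multiple of $\|v\|$. The map $\Ad(a)$ expands this part by a factor of at least $\min_\alpha e^{\alpha(\log a)}$. It follows that $\sum_\gamma\sup_F|J_{\rho(\gamma)}|<\infty$.

Let $\phi$ be a smooth $T^*$-valued $(3,q)$-form on $X$, with $q=1$ or $2$. For $g\in G$ we have, pointwise,
\[
|g^*\phi|\leq C\,\|\phi\|_\infty\,|J_g|\,\|dg\|\,\|{\textstyle\bigwedge^q}dg\|.
\]
If $\omega_X$ is the K\"ahler form, then $\int_X\|\bigwedge^qdg\|^2\leq C\int_Xg^*\omega_X^q\wedge\omega_X^{3-q}$, and the last integral does not depend on $g$. By the Cauchy-Schwarz inequality,
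\begin{equation}\label{eq:sum}
\sum_\gamma\int_F|\rho(\gamma)^*\phi|\leq C'\,\|\phi\|_\infty.
\end{equation}

Let $\theta$ be a $\Gamma$-invariant $\dbar$-closed $T$-valued $(0,1)$-form on $\Omega_\rho$. By \eqref{eq:sum}, the formula
\[
\langle\tilde\theta,\phi\rangle=\sum_\gamma\int\chi_\gamma\,\theta\wedge\phi=\sum_\gamma\int\chi\,\theta\wedge\rho(\gamma)^*\phi
\]
defines a current on $X$ that extends $\theta$. For $\phi$ of type $(3,1)$, integration by parts gives $\langle\tilde\theta,\dbar\phi\rangle=\pm\sum_\gamma\int\dbar\chi_\gamma\wedge\theta\wedge\phi$. By \eqref{eq:sum} we may exchange the sum and the integral. Since $\sum_\gamma\dbar\chi_\gamma=0$, the current $\tilde\theta$ is closed. As $H^1(X,T)=0$, we get $\tilde\theta=\dbar v$ for a distributional vector field $v$, which is smooth on $\Omega_\rho$ by elliptic regularity.
\end{proof}

Define $\A_3^*=\{\rho\in\A_3:\dim H^1(W_\rho,T)\leq16(\mathrm g-1)\}$. It is Zariski open by Grauert's semicontinuity theorem.

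\begin{prop}\label{prop:sl3}
For $\rho\in\A_3^*$ we have $H^1(\Omega_\rho,T)^\Gamma=0$. The set $\A_3^*$ contains all Hitchin and quasi-Fuchsian representations.
\end{prop}
\begin{proof}
By \eqref{eq:H0}, the spectral sequence of the covering gives an exact sequence
\[
0\to H^1(\Gamma,\g)\to H^1(W_\rho,T)\to H^1(\Omega_\rho,T)^\Gamma\to H^2(\Gamma,\g).
\]
By Poincar\'e duality, $H^2(\Gamma,\g)$ is dual to $H^0(\Gamma,\g)$, and so $\dim H^1(\Gamma,\g)=16(\mathrm g-1)+2\dim H^2(\Gamma,\g)$. If $\rho\in\A_3^*$, then $H^2(\Gamma,\g)=0$ and the first map is onto. This proves the first claim.

Hitchin and quasi-Fuchsian representations are irreducible, so they have $\dim H^1(\Gamma,\g)=16(\mathrm g-1)$. It suffices to check the hypothesis of Lemma \ref{lem:poincare}. For a Hitchin representation, each simple root has critical exponent $1$ \cite{PoS,PSW}. For a quasi-Fuchsian one, the series is $\sum_\gamma e^{-2\operatorname{dist}(o,\gamma o)}$ with $o\in\mathbb H^3$. It converges because the group has a non-empty domain of discontinuity in $\C\PP^1$.
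\end{proof}

\section{Limits of uniformized structures}\label{sec:closed}
We return to the general setting, with $c\geq2$.

\subsection{A length-area inequality}
Let $\alpha\in\Theta$. By the definition of $\Theta$, there is a $\mathsf T$-fixed point $p\in\Phi$ with $s_\alpha p\in\Phi^-$. The orbit of $p$ under the $\SL_2$-subgroup of $\alpha$ is a projective line $C_\alpha$ through $p$ and $s_\alpha p$. The root group of $\alpha$ preserves $\Phi$, so $p$ is its fixed point on $C_\alpha$. Applying this root group to $s_\alpha p$ gives a parametrization $\sigma_\alpha\colon\C\PP^1\to C_\alpha$ with
\begin{equation}\label{eq:curve}
a\,\sigma_\alpha(z)=\sigma_\alpha(e^{\alpha(\log a)}z),\qquad\sigma_\alpha^{-1}(\Phi)=\{\infty\},\qquad\sigma_\alpha^{-1}(\Phi^-)=\{0\},
\end{equation}
for $a$ in the split part of $\mathsf T$. The last two identities hold because $\Phi$ and $\Phi^-$ are disjoint, closed and $\mathsf T$-invariant.

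Fix a compact fundamental polygon $\mathcal D\subset\HH$. For $\rho\in\A$ and a smooth equivariant map $\Pi\colon\Omega_\rho\to\HH$, define
\[
\mathsf E(\Pi)=\sup_{g\in G,\ \alpha\in\Theta}\ \int_{(\Pi\circ g\circ\sigma_\alpha)^{-1}(\mathcal D)}|d(\Pi\circ g\circ\sigma_\alpha)|^2 .
\]
The integral is conformally invariant, and the area of $gC_\alpha$ does not depend on $g$. Hence
\begin{equation}\label{eq:Ebound}
\mathsf E(\Pi)\leq C_X\sup_{\Pi^{-1}(\mathcal D)}\|d\Pi\|^2,
\end{equation}
where $C_X$ depends only on $X$. By equivariance, $\mathsf E(\Pi)$ is unchanged if $\mathcal D$ is replaced by a translate.

\begin{prop}\label{prop:lengtharea}
There is a constant $C_S$, depending only on the hyperbolic surface and on $\mathcal D$, such that
\[
\ell(\gamma)\leq C_S\,\mathsf E(\Pi)\,\alpha(\lambda(\rho(\gamma)))\qquad\text{for all }\gamma\in\Gamma,\ \alpha\in\Theta .
\]
\end{prop}
\begin{proof}
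Put $\ell=\ell(\gamma)$, and use the upper half-plane model in which $\gamma(\zeta)=e^\ell\zeta$. Let $u(\zeta)=\log|\zeta|$. By Lemma \ref{lem:Pi}, $u\circ\Pi$ is a continuous function $X\to[-\infty,\infty]$. It equals $\pm\infty$ exactly on $\Lambda_{\gamma^\pm}$, and composing with $\rho(\gamma)$ increases it by $\ell$. For $g\in G$, set $v_g=u\circ\Pi\circ g\circ\sigma_\alpha$.

\emph{Step 1: an upper bound for the energy.} In the hyperbolic metric, $|\nabla u|=\sin(\arg\zeta)$. The logarithm of this function is $1$-Lipschitz, and $\int_{\{s<u<s'\}}|\nabla u|^2=\pi(s'-s)$. Therefore, if $s'-s\geq1$, the sum of $\sup_{\delta\mathcal D}|\nabla u|^2$ over the translates $\delta\mathcal D$ meeting $\{s<u<s'\}$ is at most $C_1(s'-s)$. The constant $C_1$ depends only on the area and the diameter of $\mathcal D$. Summing over these translates, we find
\begin{equation}\label{eq:upper}
\int_O|\nabla v_g|^2\leq C_1\,\mathsf E(\Pi)\,(s'-s),\qquad O=\{z: g\sigma_\alpha(z)\in\Omega_\rho,\ s<v_g(z)<s'\}.
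\end{equation}

\emph{Step 2: the choice of a curve.} Write $\rho(\gamma^j)=k_ja_jk_j'$ and $t_j=\alpha(\log a_j)$. The set $\sigma_\alpha(\{|z|\leq1\})$ is at positive distance from $\Phi$, and $k_j\Phi\to\Lambda_{\gamma^+}$ by (A2). Likewise $\sigma_\alpha(\{|z|\geq1\})$ is at positive distance from $\Phi^-$, and $(k_j')^{-1}\Phi^-\to\Lambda_{\gamma^-}$. Since $K$ acts by isometries, there is $s>0$ such that, for all large $j$,
\[
v_{k_j}<s\ \text{ on }\{|z|\leq1\},\qquad v_{(k_j')^{-1}}>-s\ \text{ on }\{|z|\geq1\}.
\]
By \eqref{eq:curve}, $v_{k_j}(e^{t_j}z)=v_{(k_j')^{-1}}(z)+j\ell$. So, with $s'=j\ell-s$, we have
\begin{equation}\label{eq:ends}
v_g<s\ \text{ on }\{|z|=1\},\qquad v_g>s'\ \text{ on }\{|z|=e^{t_j}\}
\end{equation}
for $g=k_j$, and hence for all $g$ close to $k_j$.

Since $c\geq2$, for each $x$ the set of $g$ such that $gC_\alpha$ meets $\Lambda_x$ is a proper subvariety of $G$. By Fubini's theorem, we can choose $g$ satisfying \eqref{eq:ends} such that $gC_\alpha$ misses $\Lambda_x$ for almost every $x$. Then the values of $v_g$ at points mapped into $\Lambda$ form a null set.

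\emph{Step 3: a lower bound for the energy.} Give the annulus $\{1\leq|z|\leq e^{t_j}\}$ the flat metric $|dz|/|z|$. On each radial segment $I$, the continuous function $v_g$ takes every value in $(s,s')$. By Step 2, it takes almost every such value at a point of the open set $O$, where it is smooth. Thus $\int_{I\cap O}|\nabla v_g|\geq s'-s$. Integrate over the segments, and apply the Cauchy-Schwarz inequality and \eqref{eq:upper}. This gives
\[
\big(2\pi(s'-s)\big)^2\leq2\pi t_j\cdot C_1\,\mathsf E(\Pi)\,(s'-s).
\]
Hence $2\pi(j\ell-2s)\leq C_1\mathsf E(\Pi)\,t_j$. Divide by $j$ and let $j\to\infty$.
\end{proof}

\subsection{Openness and closedness}
Let $M$ be a closed connected manifold of real dimension $2N$ with $\pi_1(M)=\Gamma$. A \textbf{developing pair} $(f,\rho)$ consists of a homomorphism $\rho\colon\Gamma\to\Aut(X)$ and a $\rho$-equivariant local diffeomorphism $f\colon\widetilde M\to X$. We give the maps $f$ the $C^1_{\mathrm{loc}}$ topology. A pair is \textbf{uniformizing} if $\rho\in\A$ and $f$ is a diffeomorphism onto $\Omega_\rho$.

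\begin{prop}\label{prop:clopen}
The uniformizing pairs form an open and closed subset of the space of developing pairs. On a compact set of uniformizing pairs, \eqref{eq:gap} holds with a uniform $\varepsilon$.
\end{prop}
\begin{proof}
A pair with $\rho\in\A$ and $f(\widetilde M)\subset\Omega_\rho$ is uniformizing. Indeed, the induced map $M\to W_\rho$ is a covering, so $f$ is a covering of $\Omega_\rho$, and Lemma \ref{lem:sc} applies. The inclusion need only be checked on a compact fundamental set, so openness follows from (A1).

Suppose that uniformizing pairs $(f_j,\rho_j)$ converge to a developing pair $(f,\rho)$. Fix a smooth equivariant map $\Pi_0\colon\widetilde M\to\HH$, and put $\Pi_j=\Pi_0\circ f_j^{-1}$. On the compact set $\Pi_0^{-1}(\mathcal D)$, the inverses $(df_j)^{-1}$ are uniformly bounded. By \eqref{eq:Ebound}, $\mathsf E(\Pi_j)$ is bounded. By Proposition \ref{prop:lengtharea}, the $\rho_j$ satisfy \eqref{eq:gap} with one $\varepsilon$. The same argument proves the last assertion of the proposition.

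The inequality \eqref{eq:gap} passes to the limit, so $\rho$ is $P$-Anosov and belongs to $\A$. Suppose that $f(p)$ lies in the limit set of $\rho$ for some $p$. For large $j$, the image of $f_j$ contains a fixed neighbourhood of $f(p)$, and by (A1) this neighbourhood meets the limit set of $\rho_j$. This is a contradiction. So $f(\widetilde M)\subset\Omega_\rho$.
\end{proof}

\section{The global uniformization theorem}\label{sec:global}

\subsection{The space of flat structures in a family}\label{sec:flat}
We first encode a structure modelled on $X$ as a section of a natural vector bundle. Choose $r$ such that an element of $\g=H^0(X,T)$ is determined by its $r$-jet at a point. On any complex $N$-manifold $M$, consider the bundle
\[
\mathcal E=\textstyle\bigwedge^{\dim\g}J^{r+1}T.
\]
If $(v_l)$ is a basis of $\g$, then the wedge product $s_X$ of the jets $j^{r+1}v_l$ is a $G$-invariant, nowhere vanishing section of $\mathcal E$ over $X$.

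The group of $(r+4)$-jets of coordinate changes of $(\C^N,0)$, together with the scalars $\C^*$, acts algebraically on the vector space of $2$-jets at $0$ of sections of $\mathcal E$. The $2$-jets of $s_X$, at all points and in all charts, lie in a single orbit $\mathsf O$. As for any algebraic action, $\overline{\mathsf O}$ and $\overline{\mathsf O}\setminus\mathsf O$ are invariant algebraic sets.

\begin{defn}
A holomorphic section of $\mathcal E$ over $M$ is \textbf{flat} if its $2$-jet at every point lies in $\mathsf O$.
\end{defn}

\begin{lem}\label{lem:flat}
Suppose that $\pi_1(M)=\Gamma$. A flat section determines a holomorphic developing pair, up to the action of $\Aut(X)$. For a holomorphic family of flat sections, the pairs can locally be chosen to depend holomorphically on the parameter. The section of $W_\rho$ induced by $s_X$ is flat, and it gives the inclusion $\Omega_\rho\subset X$.
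\end{lem}
\begin{proof}
A flat section is nowhere zero and decomposable. So it defines a subbundle $\mathcal S\subset J^{r+1}T$, and $\mathcal S$ projects isomorphically to a subbundle $\mathcal S'\subset J^rT$. Near any point $p$, there are a local biholomorphism $\phi$ to $X$ and a frame $(e_l)$ of $\mathcal S$ such that
\begin{equation}\label{eq:frame}
e_l=j^{r+1}(\phi^*v_l)+O(|z|^3),
\end{equation}
where $z$ is a coordinate centered at $p$.

We use two natural operations on jets. The Spencer operator $\mathsf D\colon J^{r+1}T\to T^*\otimes J^rT$ is a first order operator that satisfies the Leibniz rule, and its kernel consists of the jets of vector fields. The Lie bracket induces a pointwise bilinear map $J^{r+1}T\times J^{r+1}T\to J^rT$. By \eqref{eq:frame}, at $p$ the first maps $\mathcal S$ into $T^*\otimes\mathcal S'$, and the second maps $\mathcal S\times\mathcal S$ into $\mathcal S'$. Since $p$ is arbitrary, they define a connection and a bracket on $\mathcal S\cong\mathcal S'$. In the frame \eqref{eq:frame}, the connection form is $O(|z|^2)$, and the structure constants are those of $\g$ up to $O(|z|^3)$. So the connection is flat and the bracket is parallel.

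The parallel sections over $\widetilde M$ therefore form a Lie algebra of vector fields that spans every tangent space. Use \eqref{eq:frame} at a base point to identify this algebra with $\g$. Let $f$ send a point of $\widetilde M$ to its isotropy subalgebra. The map $f$ intertwines the actions of $\g$ on $\widetilde M$ and on the Grassmannian of $\g$, and it takes the base point into $X$. Hence it is a local biholomorphism to $X$. Deck transformations act on $\g$ by automorphisms that preserve $X$, which defines $\rho$.

In a family, the identification at the base point can be chosen holomorphically, because the orbit map onto $\mathsf O$ has local holomorphic sections. Parallel transport also depends holomorphically on parameters. The last claim is immediate from the construction.
\end{proof}

Now let $\mathcal M\to B$ be a marked family of $N$-dimensional manifolds over a reduced complex space. Let $B^u$ be the set of $b$ such that $M_b\cong W_\rho$ for some $\rho\in\A$. As $\A$ is invariant under $\Aut(\Gamma)$, we can always take the isomorphism to be marked. We call a flat section uniformizing if one of its developing pairs is.

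\begin{prop}\label{prop:Y}
Locally on $B$, there are a reduced complex space $Y$, a proper holomorphic map $Y\to B$, and a nowhere dense analytic subset $Z\subset Y$ with the following property. The space $Y\setminus Z$ holomorphically parametrizes the uniformizing flat sections on the fibers, up to scale. In particular, $B^u$ is analytically constructible.
\end{prop}
\begin{proof}
Locally on $B$, the cohomology of $\mathcal E$ along the fibers is computed by a complex of finite free $\mathcal O_B$-modules, compatibly with every base change \cite{BPS}. So the spaces $H^0(M_b,\mathcal E)$ are the kernels of a holomorphic matrix. The pairs $(b,[s])$ with $0\neq s\in H^0(M_b,\mathcal E)$ thus form an analytic subset of the product of $B$ with a projective space. Locally on this subset, $s$ can be chosen to vary holomorphically.

Let $Y'$ be the set of pairs such that the $2$-jet of $s$ lies in $\overline{\mathsf O}$ at every point of $M_b$. It is locally the common zero set of a collection of holomorphic functions, so it is analytic. Let $Z'\subset Y'$ be the set where this jet lies in $\overline{\mathsf O}\setminus\mathsf O$ at some point. It is analytic by Remmert's proper mapping theorem. The complement $Y'\setminus Z'$ parametrizes all the flat sections.

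Up to $G$, a flat section has finitely many developing pairs. By Lemma \ref{lem:flat} and Proposition \ref{prop:clopen}, the uniformizing sections are therefore open and closed in $Y'\setminus Z'$. An irreducible space stays connected when a proper analytic subset is removed. So the closure $Y$ of the set of uniformizing sections is a union of irreducible components of $Y'$, none contained in $Z'$. We take $Z=Y\cap Z'$.

Finally, $B^u$ is the image of $Y\setminus Z$. Since $Y\to B$ is proper, this image is constructible by the Chevalley-Remmert theorem \cite[Chapter V]{Loj}.
\end{proof}

\subsection{The holonomy near the degenerate locus}
The flat structures degenerate along $Z$. We show that their holonomies do not.

\begin{prop}\label{prop:bounded}
Suppose that $y_j\in Y\setminus Z$ converges in $Y$, and let $\rho_j\in\A$ be the holonomy of a uniformizing pair of $y_j$. Then a subsequence of $(\rho_j)$ converges in $\A$ after conjugation.
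\end{prop}
\begin{proof}
Pass to a resolution of singularities and to a subsequence. We may then replace $Y$ by a polydisc $U$, with $y_j\to0$ and with $Z$ a proper analytic subset of $U$. By Proposition \ref{prop:clopen}, the $G$-classes of uniformizing pairs form a finite covering $\widehat U\to U\setminus Z$. Locally on $\widehat U$, the holonomy $\rho\in\A$ can be chosen holomorphically.

Fix $\gamma\neq1$. Let $\mathfrak n_x\subset\g$ be the nilradical of the parabolic subalgebra $\xi_\rho(x)$. The subspace $\mathfrak n_{\gamma^+}$ depends holomorphically on $\rho$, because $\xi_\rho(\gamma^+)$ is an attracting fixed point. The eigenvalues of $\Ad\rho(\gamma)$ on it have moduli $e^{\beta(\lambda(\rho(\gamma)))}>1$, where $\beta$ runs over the roots of the nilradical of $P$. Their product
\[
m_\gamma=\det\big(\Ad\rho(\gamma)|_{\mathfrak n_{\gamma^+}}\big)
\]
is a holomorphic function on $\widehat U$.

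\emph{Step 1: the function $m_\gamma^2$ has a logarithm on $\widehat U$.} Let $\nu_x$ span the top exterior power of $\mathfrak n_x$. The Killing form induces a pairing, and $\langle\nu_x,\nu_y\rangle\neq0$ for $x\neq y$ by (A1). Fix $x_0\neq\gamma^\pm$. For $x\neq\gamma^\pm$, consider the cross ratio
\[
\mathsf b_x=\frac{\langle\nu_{\gamma^+},\nu_{x_0}\rangle\,\langle\nu_{\gamma^-},\nu_x\rangle}{\langle\nu_{\gamma^+},\nu_x\rangle\,\langle\nu_{\gamma^-},\nu_{x_0}\rangle}.
\]
It is a well-defined function $\widehat U\to\C^*$, jointly continuous in $x$ and the point of $\widehat U$. We have $\mathsf b_{x_0}=1$. Since $\rho(\gamma)$ multiplies $\nu_{\gamma^\pm}$ by $m_\gamma^{\pm1}$, we also have $\mathsf b_{\gamma x_0}=m_\gamma^2$. The points $x_0$ and $\gamma x_0$ lie in the same component of $\partial\HH\setminus\{\gamma^\pm\}$. So $m_\gamma^2$ is null-homotopic, and it has a holomorphic logarithm.

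\emph{Step 2: an upper bound.} Sum this logarithm over the sheets of the covering. We obtain a holomorphic function $h$ on $U\setminus Z$ with positive real part. The function $(h-1)/(h+1)$ is bounded, so it extends to $U$. By the maximum principle, the extension has modulus less than $1$. Hence $h$ is bounded near $0$. Each sheet contributes a positive real part, so $|m_\gamma|$ is bounded along our sequence. The highest root is among the roots $\beta$, and therefore $\lambda(\rho_j(\gamma))$ is bounded. By (A4), a subsequence of $(\rho_j)$ converges after conjugation to some $\rho_\infty\in\Hom(\Gamma,G)$.

\emph{Step 3: a lower bound.} The function $-\min_{\alpha\in\Theta}\alpha(\lambda(\rho(\gamma)))$ is the logarithm of the spectral radius of $\Ad\rho(\gamma)^{-1}$ on $\mathfrak n_{\gamma^+}$. So it is plurisubharmonic on $\widehat U$ \cite{Ves}. Its maximum $\varphi_\gamma$ over the sheets is a negative plurisubharmonic function on $U\setminus Z$, and hence it extends plurisubharmonically to $U$.

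After a linear change of coordinates, there is a closed polydisc $\overline\Delta\times\overline{\Delta'}$ around $0$, with $\dim\Delta=1$, such that $\partial\Delta\times\overline{\Delta'}$ misses $Z$. On this compact set, Proposition \ref{prop:clopen} gives $\varphi_\gamma\leq-\varepsilon\ell(\gamma)$ with $\varepsilon$ independent of $\gamma$. By the maximum principle, the same bound holds on $\Delta\times\Delta'$. Thus $\rho_\infty$ satisfies \eqref{eq:gap}, and it belongs to $\A$.
\end{proof}

\subsection{Proof of Theorems A and B}
Recall that $\A^*=\A$ if $c\geq3$, and that $\A^*=\A_3^*$ if $X=X_3$.

\begin{thm}\label{thm:general}
Let $G$ be a complex simple group of adjoint type, let $X$ be a flag variety with $H^0(X,T)=\g$, and let $\Phi\subset X$ be a balanced thickening of codimension $c\geq2$.
\begin{enumerate}
\item If $\U(\rho)=\U(\rho')$, then $\rho$ and $\rho'$ are conjugate in $\Aut(X)$.
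\item If $\U(\rho_j)$ converges in $\T(W)$, then a subsequence of $(\rho_j)$ converges in $\A$ after conjugation.
\end{enumerate}
Suppose in addition that $c\geq3$ or that $X=X_3$.
\begin{enumerate}
\setcounter{enumi}{2}
\item The map $\U$ is open on $\A^*$.
\item For every family over a reduced complex space $B$, the set $B^*$ of points $b$ with $M_b\cong W_{\rho_b}$ for some $\rho_b\in\A^*$ is Zariski open.
\item If $B$ is a connected manifold, the family is marked, and $B^*\neq\emptyset$, then $b\mapsto[\rho_b]$ extends to a holomorphic map from $B$ to the image of $\A$ in $\Hom(\Gamma,G)/\!/\Aut(X)$.
\end{enumerate}
\end{thm}
\begin{proof}
Part (1) is Proposition \ref{prop:torelli}.

For (2), let $B$ be the reduced Kuranishi space of a limit of the sequence $\U(\rho_j)$. There are points $b_j\to0$ and marked isomorphisms $M_{b_j}\cong W_{\rho_j}$. They define points $y_j\in Y\setminus Z$ over $b_j$, with holonomy $\rho_j$. Since $Y\to B$ is proper, a subsequence of $(y_j)$ converges. Now apply Proposition \ref{prop:bounded}.

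By \eqref{eq:H0} and Proposition \ref{prop:sl3}, Proposition \ref{prop:complete} applies at every point of $\A^*$. This proves (3), and it shows that $B^*$ is open.

Statement (4) is local on $B$. We may assume that the fibers have dimension $N$ and that the family is marked, since otherwise $B^*$ is locally empty. If $c\geq3$, then $B^*=B^u$. If $X=X_3$, then $B^*$ is the intersection of $B^u$ with the Zariski open set where $\dim H^1(M_b,T)\leq16(\mathrm g-1)$. In both cases $B^*$ is constructible, by Proposition \ref{prop:Y}. Its complement is closed and constructible, hence analytic.

In (5), the map $b\mapsto[\rho_b]$ is well defined on $B^*$ by (1), and holomorphic by Proposition \ref{prop:complete}. It takes values in an affine variety. By (2), it is locally bounded on $B$, and all of its limit values lie in the image of $\A$. Riemann's extension theorem concludes the proof.
\end{proof}

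For $X=X_n$, the group $\Aut(X)$ is generated by $\PSL(n,\C)$ and the duality that exchanges lines and hyperplanes. This duality preserves $\A_n$, and it takes the domain of $\rho$ to the domain of the dual representation. So Theorems A and B follow from Theorem \ref{thm:general} and Proposition \ref{prop:sl3}. \qed

\subsection{Proof of Theorem C}
Let $n\geq4$ be even, and let $V=\C^n$ be the irreducible representation of $\SL(2,\C)$. It carries an invariant symplectic form. Choose a basis $e_1,\dots,e_n$, with $e_i$ of weight $n+1-2i$, and let $F^i$ be the span of $e_1,\dots,e_i$. Then $(F^i)^\perp=F^{n-i}$. Write $u\cdot w$ and $u\wedge w$ for the symmetric and skew parts of $u\otimes w$.

\emph{Step 1: a degeneration of $X_n$.} For $t\in\C$, let
\[
\mathcal X_t=\big\{\big([u],\,[u\cdot(su+tw)+u\wedge w]\big): s\in\C,\ w\in u^\perp\big\}\subset\PP(V)\times\PP(V\otimes V),
\]
where the zero tensor is omitted. For fixed $u$ and $t$, the tensor is linear in $(s,w)$, with kernel spanned by $(-t,u)$. So the union of the $\mathcal X_t$ is a $\PP^{n-2}$-bundle over $\PP(V)\times\C$. In particular, it is a smooth family over $\C$, invariant under $\mathrm{Sp}(V)$.

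For $t\neq0$, put $v=su+tw$. The tensor becomes $u\cdot v+t^{-1}u\wedge v$, which is the image of $u\otimes v$ under an $\mathrm{Sp}(V)$-equivariant automorphism of $V\otimes V$. Hence $(L,H)=(\C u,v^\perp)$ defines an equivariant isomorphism $\mathcal X_t\cong X_n$.

\emph{Step 2: a family of quotients.} Embed $\PP(V)\times\PP(V\otimes V)$ in $\PP(E)$, where $E=V\otimes\mathrm{Sym}^n(V\otimes V)$. All weights of $E$ are odd, so the sum $E^+$ of the positive weight spaces has half the dimension of $E$. Thus $\PP(E^+)$ is a balanced thickening for $\PSL(E)$, and the quasi-Fuchsian group underlying $\rho$ is Anosov with respect to its stabilizer. By (A3), $\Gamma$ acts properly and cocompactly on the associated domain $\Omega^E\subset\PP(E)$. The manifolds
\[
M_t=\Gamma\backslash(\mathcal X_t\cap\Omega^E)
\]
are therefore the fibers of a proper holomorphic submersion onto $\C$.

We claim that $\mathcal X_t\cap\PP(E^+)=\Phi$ for $t\neq0$. Let $i$ and $i'$ be minimal with $u\in F^i$ and $v\in F^{i'}$. Since $v\in u^\perp$, we have $i+i'\neq n+1$. The lowest weight that occurs in the corresponding vector of $E$ is
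\[
(n+1-2i)+2n(n+1-i-i').
\]
It is positive exactly when $i+i'\leq n$, that is, when $L\subset F^i\subset H$. This proves the claim. Both limit sets are obtained by moving these thickenings by the same elements of $\SL(2,\C)$. So $\mathcal X_t\cap\Omega^E=\Omega_\rho$ and $M_t\cong W_\rho$ for $t\neq0$.

\emph{Step 3: the central fiber.} By Ehresmann's theorem, the open subset $\mathcal X_0\cap\Omega^E$ of $\mathcal X_0$ is the universal cover of $M_0$. Rescaling the symmetric part of $V\otimes V$ gives a non-trivial action of $\C^*$ on $\mathcal X_0$ that commutes with $\mathrm{Sp}(V)$. Suppose that $M_0\cong W_{\rho'}$ for some $\rho'\in\A_n$. By \eqref{eq:H0}, $\mathfrak{sl}_n$ would contain a copy of $\mathfrak{sp}(V)$ with non-zero centralizer. But every non-trivial $n$-dimensional representation of $\mathfrak{sp}(V)$ is irreducible, so this contradicts Schur's lemma. \qed

\end{document}
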